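\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ep}{\hfill$\blacksquare$\medskip}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{hypo}{Hypothesis}
\numberwithin{equation}{section}

\begin{document}
\title{Keldysh's formula and the ionization of hydrogen by a laser pulse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If the photon energy of a laser is small compared with the binding energy of an atom, Fermi's Golden Rule does not see the decay of the atom. The decay is then computed from the formulas of Keldysh and of Perelomov, Popov and Terent'ev. We prove these formulas, exponent and prefactor, for linearly polarized transform-limited pulses and every value of the Keldysh parameter. The result covers hydrogen and radial potentials with or without Coulomb tail. It also gives the energy distribution of the liberated electron, and the fraction which the Coulomb tail recaptures in Rydberg states.
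\end{abstract}

\section{Introduction}

Let $H_0=\frac12D^2+V$, $D=-i\nabla$, be the Hamiltonian of a one electron atom in $L^2(\bR^3)$. A linearly polarized pulse with frequency scale $\omega$ exerts the force $\omega E(\omega t)e_1$. With $s=\omega t$, $\beta=1/\omega$ and $A'=E$, the Schr\"odinger equation is
\begin{equation}\label{eq:S}
i\partial_sv=\beta H(s)v,\qquad H(s):=\tfrac12(D+A(s)e_1)^2+V .
\end{equation}
For rapidly decreasing $A$ and $E$ every solution has asymptotes $v_\pm=\lim_{s\to\pm\infty}e^{i\beta sH_0}v(s)$, and $S:v_-\mapsto v_+$ is unitary. The ionization probability of a bound state $\varphi$ is
\[\cP:=\Vert\one(H_0\ge0)S\varphi\Vert^2,\]
where $\one(H_0\in I)$ denotes a spectral projection. Our main result is the asymptotics of $\cP$ as $\omega\to0$ with $E$ fixed. This is Keldysh's regime: the number of photons needed to ionize tends to infinity, while the ratio of frequency to field strength is fixed and arbitrary.

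\begin{hypo}[${\bf A}$]\
\begin{enumerate}
\item $V(x)=-Z/|x|+V_0(|x|)$, where $Z\ge0$ and $V_0$ is real, bounded and compactly supported. $H_0$ has a negative eigenvalue.
\item $A=q'$ and $E=q''$, where $q(s)=-\int_\bR a(\lambda)\cos(\lambda s)\,d\lambda$. Here $a\ge0$ is even and not identically zero, and $e^{c\lambda}a(\lambda)$ is a Schwartz function for every real $c$.
\end{enumerate}
\end{hypo}

The second condition says that all frequencies are in phase at the peak of the pulse. An example is $q(s)=-{\mathcal F}e^{-s^2/L^2}\cos s$ with ${\mathcal F},L>0$. The function $q$ is entire and decreases rapidly, with all derivatives, on horizontal strips.

Let $\varphi>0$ be the normalized ground state, $-\kappa^2/2$ its energy, and $\nu:=Z/\kappa$. Outside the support of $V_0$, $|x|\varphi$ is a Whittaker function, so
\[\varphi(x)\sim c_\varphi|x|^{\nu-1}e^{-\kappa|x|}\qquad(|x|\to\infty)\]
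with $c_\varphi>0$. For hydrogen $Z=\kappa=\nu=1$ and $c_\varphi=\pi^{-1/2}$.

The function $k(\tau):=\Im A(i\tau)$ vanishes at $0$ and is increasing and strictly convex for $\tau>0$. Define the tunnelling time $\tau_*>0$ by $k(\tau_*)=\kappa$, and put
\[W:=\frac12\int_0^{\tau_*}(\kappa^2-k(\tau)^2)\,d\tau,\qquad E_*:=E(i\tau_*),\qquad\tau_1:=\tau_*-\frac{\kappa}{E_*}>0 .\]
The complex classical trajectory $y(s):=q(s)-q(i\tau_*)$ leaves the nucleus at time $i\tau_*$. For real $s$ it satisfies $y(s)\ge y_0:=y(0)>0$, and it ends at $y_\infty:=-q(i\tau_*)$. Finally let
\[\Lambda:=\kappa\tau_*\exp\int_0^{\tau_*}\Big(\frac{\kappa}{y(i\tau)}-\frac1{\tau_*-\tau}\Big)d\tau .\]

\begin{theorem}\label{thm:main}
Assume $({\bf A})$. For every $\lambda\in\bR$, as $\omega\to0$,
\[\Vert\one(H_0\ge\omega\lambda)S\varphi\Vert^2=\frac{c_\varphi^2\Lambda^{2\nu}}{\kappa E_*}\;\omega^{\frac12-2\nu}\,e^{-2W/\omega}\,\big(I(\lambda)+o(1)\big),\]
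where
\[I(\lambda):=\int_{\{P\in\bR^3:\ P^2/2-Z/y_\infty\ge\lambda\}}e^{-\tau_1P_1^2-\tau_*(P_2^2+P_3^2)}\,dP>0 .\]
The case $\lambda=0$ is the asymptotics of $\cP$. For every sufficiently small $\delta>0$ the same formula holds for $\Vert\one(H_0>-\delta)S\varphi\Vert^2$, with $I(\lambda)$ replaced by $I(-\infty)=\pi^{3/2}\tau_*^{-1}\tau_1^{-1/2}$.
\end{theorem}

We add some remarks on the background; for the physics literature see the review \cite{po}.

The exponent $2W/\omega$ was predicted by Keldysh \cite{kel}. The prefactor is due to Perelomov, Popov and Terent'ev \cite{ppt}, and the Coulomb factor $(\Lambda/\omega)^{2\nu}$ to Perelomov and Popov \cite{pp}. These works treat monochromatic fields, and Section \ref{sec:long} recovers their constants. The derivations either neglect the potential after the escape, which is the strong field approximation \cite{kel,re}, or correct for it along a trajectory in imaginary time. They give no control of the error. To our knowledge not even the exponent had been proved. The fraction $1-I(0)/I(-\infty)$, which is positive exactly if $Z>0$, tunnels but ends in Rydberg states. Such recapture was observed in \cite{nu}.

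Our starting point was the work of Asch, Bourget, Cort\'es and Fern\'andez \cite{abcf}. They bound the sojourn time in the AC Stark effect from below by the inverse of an energy width whose leading term is given by the Golden Rule. For a monochromatic field this term vanishes if the photon energy is below the binding energy, as it usually is for optical lasers. The resonance theory of Yajima and Graffi \cite{y,gy} reaches higher orders, for small fields at fixed frequency. For static fields the exponentially small width was established by Harrell and Simon \cite{hs}. For periodic forcing of arbitrary size, complete ionization was proved for a one dimensional point interaction \cite{cls} and for a non-dipole forcing of hydrogen \cite{clt}. Bounds for short or intense pulses are given in \cite{fks,fps}.

Equation (\ref{eq:S}) is also an adiabatic problem. The general theory gives upper bounds $e^{-c/\omega}$ for leaving an isolated part of the spectrum \cite{ne,ma}, and asymptotic formulas for two levels which cross at a complex time \cite{jkp,jp}. Here no two levels cross. The ground state meets the continuum at time $i\tau_*$, and there may be infinitely many levels in between.

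The new tool is a bound in complex time for solutions which end near or in the continuum. It combines an Agmon weight \cite{ag} in the imaginary direction with an ordinary differential equation for the bound states in the real direction. We prove it in Section \ref{sec:apriori}, where it shows that Keldysh's exponent gives an upper bound for every bound state of a general potential. In Section \ref{sec:sfa} we use it to justify a strong field approximation with exponentially small relative error. Theorem \ref{thm:main} is proven in Section \ref{sec:main}, and Section \ref{sec:long} treats long pulses.

\section{A priori bound in complex time and Keldysh's exponent}\label{sec:apriori}

In this section $({\bf A}).1$ may be weakened. It suffices that $V$ is real, is bounded from $H^1$ to $L^2$, and tends to zero at infinity. Then $\varphi$ may be any normalized eigenvector with energy $-\kappa^2/2<0$. Throughout, $c,C>0$ do not depend on $\beta$, and scalar products are antilinear on the left.

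Write $\Vert f\Vert_\alpha:=\Vert e^{\alpha|x|}f\Vert$. We use the following facts \cite{ct,ag}. An eigenfunction with energy $-\mu^2/2<0$ and its gradient have finite norm $\Vert\cdot\Vert_\alpha$ for $\alpha<\mu$. The reduced resolvent at that energy, also when followed by at most two derivatives, is bounded for $\Vert\cdot\Vert_\alpha$, locally uniformly in $0\le\alpha<\mu$.

Let $k_\sigma(\tau):=\Im A(\sigma+i\tau)=\int a(\lambda)\lambda\cos(\lambda\sigma)\sinh(\lambda\tau)\,d\lambda$. For real $\sigma$ and $0\le\tau\le\tau_*$,
\begin{equation}\label{eq:k}
|\Re E(\sigma\pm i\tau)|\le k'(\tau),\quad |k_\sigma|\le\big(1-c\min(\sigma^2,1)\big)k,\quad |k_\sigma-k|\le C\sigma^2k .
\end{equation}
Indeed $a\ge0$, $k(\tau)$ is comparable with $\tau$, and $\int a\lambda^2(1-|\cos\lambda\sigma|)d\lambda\ge c\min(\sigma^2,1)$.

For $\Im s<\Im s'$ the free propagator
\[U^0(s,s'):=\exp\Big(-\frac{i\beta}2\int_{s'}^s(D+A(z)e_1)^2dz\Big)\]
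is bounded and holomorphic. For fixed $\beta$ its norm from $L^2$ to $H^1$ is $O(|s-s'|^{-1/2})$ as $s'-s\to0$ non-tangentially. So the Dyson series in $V$ along the segment from $s'$ to $s$ converges locally uniformly to a holomorphic family $U(s,s')$. This is the evolution operator of a parabolic problem on the segment \cite[Ch.~5]{pa}. It maps into $H^2$, and
\[i\partial_sU=\beta H(s)U,\qquad i\partial_{s'}U=-\beta UH(s')\ \text{ on }H^2 .\]
For real arguments $U$ and $U^0$ denote the unitary propagators.

If $v$ solves (\ref{eq:S}) on $\bR$, then $v(s):=U(s,\sigma)v(\sigma)$ does not depend on $\sigma\in\bR$; differentiate for data in $H^2$ and use density. This continues $v$ to $\Im s<0$. The Dyson series also shows that $U(\sigma-i\tau,\sigma)$ is bounded uniformly in $\sigma$ and tends to $e^{-\beta\tau H_0}$ in norm as $\sigma\to\pm\infty$.

In the length gauge, $\chi(s):=e^{iA(s)x_1}v(s)$ solves
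\[i\partial_s\chi=h(s)\chi,\qquad h(s):=\beta H_0-E(s)x_1 .\]
Let $u$ be given on a horizontal or vertical segment in $\Im s\ge0$, with $e^{-iAx_1}u$ continuous in $H^2$ and $C^1$ in $L^2$. Then
\begin{equation}\label{eq:pair}
i\partial_s\langle\chi(\bar s),u(s)\rangle=\langle\chi(\bar s),(i\partial_s-h(s))u(s)\rangle .
\end{equation}
If $e^{-iAx_1}u=e^{i\beta\kappa^2s/2}(c_\pm\varphi+o(1))$ at the two ends of a horizontal line, then
\begin{equation}\label{eq:ends}
\langle\chi(\bar s),u(s)\rangle\to c_\pm\langle v_\pm,\varphi\rangle\qquad(\Re s\to\pm\infty).
\end{equation}
Note that $\langle v_-,\varphi\rangle=\langle v_+,S\varphi\rangle$ is the amplitude we want to compute.

\begin{propo}\label{prop:apriori}
For every $\eta>0$ there are $\delta,C>0$ with the following property. If $\beta\ge1$, $\Vert v_+\Vert=1$ and $v_+\in\operatorname{Ran}\one(H_0>-\delta)$, then for $\sigma\in\bR$ and $0\le\tau\le\tau_*$
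\[\Vert\chi(\sigma-i\tau)\Vert_{-k(\tau)-\eta}\le C\exp\Big(\frac\beta2\int_0^\tau k^2+\beta\eta\Big).\]
\end{propo}

\noindent{\bf Proof.} It suffices to obtain $O(\eta)$ in place of the last $\eta$, with a constant independent of $\eta$. Let $\delta=2\eta^2$ and
\[b:=k(\tau)+\eta,\qquad\rho:=(|x|-L)_+,\qquad\Pi:=\one\big(H_0<-\tfrac12(b+\eta)^2\big),\]
with $L$ to be fixed. $\Pi$ has finite rank, and $[0,\tau_*]$ splits into finitely many intervals on which it is constant. We work on one of them. The eigenfunctions $\varphi_j$ spanning $\operatorname{Ran}\Pi$ decay at every rate below $b+\eta$, so $\Pi$ acts on $\chi=\chi(\sigma-i\tau)$. Put
\[f:=e^{-b\rho}(1-\Pi)\chi,\qquad M(\tau):=\sup_\sigma\Vert f\Vert,\qquad N(\tau):=\sup_\sigma\Vert e^{-b\rho}\chi\Vert .\]
Both suprema are finite by (\ref{eq:k}), and $M\le CN$.

\emph{The real direction.} We have $i\partial_\sigma\Pi\chi=\beta H_0\Pi\chi-E\,\Pi x_1\chi$. The first term generates a unitary group. Also $\Pi\chi\to0$ as $\sigma\to+\infty$, since $\Pi v_+=0$. Hence
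\[\Vert\Pi\chi(\sigma-i\tau)\Vert\le C\int_\sigma^\infty|E(\sigma'-i\tau)|\,\big(\Vert\Pi\chi(\sigma'-i\tau)\Vert+M(\tau)\big)\,d\sigma' .\]
Gronwall's lemma gives $\Vert\Pi\chi\Vert\le CM$. So $N\le CM$.

\emph{The imaginary direction.} Here $\partial_\tau(1-\Pi)\chi=-h(1-\Pi)\chi+E[x_1,\Pi]\chi$. By (\ref{eq:k}), $x_1\Re E-k'\rho\le CL$, so the decreasing weight absorbs the electric potential:
\begin{equation}\label{eq:vert}
\tfrac12\partial_\tau\Vert f\Vert^2\le-\beta\big\langle f,(H_0-\tfrac12b^2\one_{|x|>L})f\big\rangle+CN\Vert f\Vert .
\end{equation}
Take a partition $j_1^2+j_2^2=1$ with $j_1=1$ for $|x|\le L/2$, $j_1=0$ for $|x|\ge L$, and gradients $O(1/L)$. By IMS localization the form in (\ref{eq:vert}) is at least
\[\langle j_1f,H_0j_1f\rangle-\tfrac12b^2\Vert j_2f\Vert^2-o(1)\Vert f\Vert^2\qquad(L\to\infty).\]
Now $H_0\ge-\frac12(b+\eta)^2+(\inf\sigma(H_0))\Pi$. Since $f\perp e^{b\rho}\varphi_j$,
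\[|\langle\varphi_j,j_1f\rangle|=|\langle(j_1-e^{b\rho})\varphi_j,f\rangle|\le\Vert\one_{|x|>L/2}\varphi_j\Vert_b\,\Vert f\Vert=o(1)\Vert f\Vert .\]
We can therefore fix $L$, independently of $\beta$ and $\tau$, so that the form is at least $-p(\tau)\Vert f\Vert^2$ with $p:=\frac12(b+\eta)^2+\eta$. It follows that
\[\partial_\tau\Vert f\Vert\le\beta p\Vert f\Vert+CM(\tau).\]
Integrate, take the supremum over $\sigma$, and apply Gronwall's lemma. If $\tau'$ is the left endpoint of the interval, we get $N(\tau)\le C\exp(\beta\int_{\tau'}^\tau p)\,N(\tau')$. Since $N(0)\le1$ and $p=\frac12k^2+O(\eta)$, finitely many such steps prove the claim. \ep

\begin{theorem}\label{thm:upper}
For every potential and every bound state admitted in this section,
\[\limsup_{\omega\to0}\ \omega\log\cP\le-2W .\]
\end{theorem}

\noindent{\bf Proof.} Let $v_+\in\operatorname{Ran}\one(H_0\ge0)$ be normalized and let $k(\tau)+\eta<\kappa$. Apply (\ref{eq:pair}) and (\ref{eq:ends}) to $u=e^{i\beta\kappa^2s/2}\varphi$ on the line $s=\sigma+i\tau$:
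\[\langle v_+,S\varphi\rangle=i\int_\bR e^{i\beta\kappa^2s/2}E(s)\langle\chi(\bar s),x_1\varphi\rangle\,d\sigma .\]
By Proposition \ref{prop:apriori} this is at most $C\exp(-\frac\beta2\int_0^\tau(\kappa^2-k^2)+\beta\eta)$ in modulus. After taking the upper limit, let $\eta\to0$ and $\tau\to\tau_*$. \ep

\section{Strong field approximation for the ground state}\label{sec:sfa}

From now on we assume $({\bf A})$, $\beta$ is large, and $s=\sigma+i\tau_*$ unless stated otherwise. We split the potential into an exterior and an interior part:
\[R:=(\log\beta)^{1/2},\quad m(x):=\max(|x|,R),\quad V^e:=-Z/m,\quad V^i:=V-V^e .\]
Then $|V^e|\le Z/R$, $V^i$ is supported in $|x|\le R$, and $\Vert V^i\Vert_{L^2}\le CR^{1/2}$. Let $U^e$ and $h^e$ be defined as $U$ and $h$, with $V^e$ in place of $V$. In the length gauge the propagator is
\[\widetilde U^e(z,s):=e^{iA(z)x_1}U^e(z,s)e^{-iA(s)x_1}.\]
Put $J:=\frac12\int_0^{\tau_*}k^2$, so that $W=\frac12\kappa^2\tau_*-J$.

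For $0\le\tau<\tau_*$ let $T=\beta(\tau_*-\tau)$ and
\[X_t:=\int_0^tk_\sigma(\tau_*-t'/\beta)\,dt',\qquad Y_t:=x+X_te_1+B_t\qquad(0\le t\le T),\]
where $B$ is Brownian motion in $\bR^3$. Along the vertical segment $U^e$ is a heat flow with a complex vector potential which is constant in space. In the Feynman--Kac--It\^o formula \cite{si} its imaginary part is removed by a Cameron--Martin shift. This gives
\begin{equation}\label{eq:FK}
\langle f',U^e(\sigma+i\tau,s)f\rangle=e^{\frac\beta2\int_\tau^{\tau_*}k_\sigma^2}\int dx\,f(x)\,\bE\Big[\overline{f'(Y_T)}\,e^{i\phi}\,e^{-\int_0^TV^e(Y_t)dt}\Big],
\end{equation}
with the real phase $\phi=-\int_0^T\Re A(s-it/\beta)\,e_1\cdot dY_t$. Omitting $V^e$ gives $U^0$.

\begin{lemma}\label{lem:ext}
There are $\sigma_0,\epsilon,c_1>0$ such that $k_\sigma\ge k/2$ for $|\sigma|\le\sigma_0$, $|k_\sigma(\tau_*)|\le\kappa-\epsilon$ for $|\sigma|\ge\sigma_0$, and
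\begin{align}
\Vert V^i\widetilde U^e(\sigma+i\tau,s)f\Vert&\le\frac{e^{o(\beta)}}{(\tau_*-\tau)^{3/4}}\,e^{\frac\beta2\int_\tau^{\tau_*}k^2-c_1\beta(\tau_*-\tau)}\Vert f\Vert_{\kappa-\epsilon}&&(\sigma\in\bR),\label{eq:ext1}\\
\Vert\widetilde U^e(\sigma,s)f\Vert&\le e^{\beta(J-c_1\tau_*)+o(\beta)}\Vert f\Vert_{\kappa-\epsilon}&&(|\sigma|\ge\sigma_0),\label{eq:ext2}
\end{align}
uniformly in $\sigma$ and $0\le\tau<\tau_*$.
\end{lemma}

\noindent{\bf Proof.} Let $p_T$ be the heat kernel. By (\ref{eq:FK}), the kernel of $\widetilde U^e(\sigma+i\tau,s)$ at $(x',x)$ is bounded in modulus by
\[e^{ZT/R}\exp\Big(-k_\sigma(\tau)x_1'+k_\sigma(\tau_*)x_1+\frac\beta2\int_\tau^{\tau_*}k_\sigma^2\Big)\,p_T(x'-x-X_Te_1).\]
Completing the square shows that this expression is unchanged if $k_\sigma$ is replaced by $k_\sigma-\ell$ everywhere, including in $X_T$, for a constant $\ell$.

Choose $\sigma_0$ by (\ref{eq:k}). Since $k$ increases, its mean over $[\tau,\tau_*]$ is at least its mean $\bar k$ over $[0,\tau_*]$. Choose $\epsilon\le\bar k/2$ so small that $|k_\sigma|\le(1-\epsilon/\kappa)k$ for $|\sigma|\ge\sigma_0$. Take $\ell=\epsilon$ if $|\sigma|<\sigma_0$, and $\ell=0$ otherwise. In both cases
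\[|k_\sigma(\tau_*)-\ell|\le\kappa-\epsilon,\qquad\int_\tau^{\tau_*}(k_\sigma-\ell)^2\le\int_\tau^{\tau_*}k^2-2c_1(\tau_*-\tau)\]
for some $c_1>0$. Now (\ref{eq:ext1}) follows from $\Vert p_T\Vert_{L^2}\le T^{-3/4}$ and the properties of $V^i$. For (\ref{eq:ext2}) use $\Vert p_T\Vert_{L^1}=1$ and $k_\sigma(0)=\ell=0$. \ep

Next we dress the ground state. The method is the optimal truncation of adiabatic theory \cite{ne,jp}, here in a scale of weighted spaces.

\begin{lemma}\label{lem:dress}
There are $c_2>0$ and a function $u(s)=e^{i\beta\kappa^2s/2+i\alpha(s)}(\varphi+w(s))$ with the following properties on the line $\Im s=\tau_*$. The function $w$ and its first two $x$-derivatives are holomorphic for the norm $\Vert\cdot\Vert_{\kappa-3\epsilon/4}$ and are $O(\beta^{-1}\langle\sigma\rangle^{-2})$ in that norm. The phase $\alpha$ is $O(1/\beta)$, has limits at $\pm\infty$, and vanishes at $-\infty$. Finally
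\[\Vert(i\partial_s-h(s))u(s)\Vert_{\kappa-\epsilon}\le C\langle\sigma\rangle^{-2}e^{-\beta(\kappa^2\tau_*/2+c_2)} .\]
\end{lemma}

\noindent{\bf Proof.} For holomorphic $w\perp\varphi$ put
\[\mu:=-E\langle x_1\varphi,w\rangle,\qquad\alpha:=-\int_{-\infty}^s\mu,\qquad{\mathcal N}(w):=i\partial_sw+(\mu+Ex_1)(\varphi+w).\]
Then ${\mathcal N}(w)\perp\varphi$, because $\langle\varphi,x_1\varphi\rangle=0$, and
\[(i\partial_s-h)u=e^{i\beta\kappa^2s/2+i\alpha}\big({\mathcal N}(w)-\beta(H_0+\kappa^2/2)w\big).\]
For $\epsilon/4\le r\le\epsilon/2$ let $[w]_r$ be the supremum of $\langle\Re s\rangle^2\Vert w(s)\Vert_{\kappa-\epsilon+r}$ over $|\Im s|<\tau_*+r$. Cauchy's estimate and $|x|e^{-t|x|}\le1/t$ give
\[[{\mathcal N}(w)-{\mathcal N}(w')]_{r'}\le\frac C{r-r'}[w-w']_r\qquad\text{if }r'<r\text{ and }[w]_r,[w']_r\le1 .\]

Let $R_0$ be the reduced resolvent of $H_0$ at $-\kappa^2/2$. Define $w_0=0$ and $w_{j+1}=\beta^{-1}R_0{\mathcal N}(w_j)$. Put $r_j=\frac\epsilon2-\frac{j\epsilon}{4n}$ and $d_j=[w_{j+1}-w_j]_{r_j}$ for $0\le j\le n$. Then $d_0\le C/\beta$. Moreover $d_j\le C(n/\beta)d_{j-1}$ as long as $d_0+\dots+d_{j-1}\le1$. With $n=\lfloor c\beta\rfloor$ and $c$ small, induction gives $d_j\le C2^{-j}/\beta$ and $[{\mathcal N}(w_j)]_{r_j}\le C$. The function $w=w_n$ has the required bounds, and its remainder ${\mathcal N}(w_n)-{\mathcal N}(w_{n-1})$ is $O(2^{-n})$ in the norm $[\,\cdot\,]_{\epsilon/4}$. \ep

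We define the emitted wave at time zero by
\begin{equation}\label{eq:g}
g:=-i\beta\int_{-\sigma_0}^{\sigma_0}U(0,\sigma)g_\sigma\,d\sigma,\qquad g_\sigma:=U^e(\sigma,s)\,e^{-iA(s)x_1}V^iu(s).
\end{equation}
Let $g_+$ be the outgoing asymptote of $U(\sigma,0)g$.

\begin{theorem}\label{thm:sfa}
There are $\delta,c>0$ such that for large $\beta$
\[\Vert\one(H_0>-\delta)(S\varphi-g_+)\Vert\le e^{-\beta(W+c)} .\]
\end{theorem}

\noindent{\bf Proof.} Fix $\eta=\frac14\min(c_2,\epsilon/4)$. Let $\delta<\kappa^2/2$ and $v,\chi$ be as in Proposition \ref{prop:apriori}. We write $\simeq$ for equality up to $O(e^{-\beta(W+c)})$, uniformly in $v$. Abbreviate $M_\sigma:=\widetilde U^e(\sigma,s)$.

Let $e^{-iA(s)x_1}f\in L^2$. Formula (\ref{eq:pair}) on the vertical segment gives
\[\langle\chi(\bar s),f\rangle=\langle\chi(\sigma),M_\sigma f\rangle-\beta\int_0^{\tau_*}\langle\chi(\sigma-i\tau),V^i\widetilde U^e(\sigma+i\tau,s)f\rangle\,d\tau .\]
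The integrand involves $\chi$ only on $|x|\le R$. By Proposition \ref{prop:apriori} and Lemma \ref{lem:ext},
\begin{align}
|\langle\chi(\bar s),f\rangle-\langle\chi(\sigma),M_\sigma f\rangle|&\le e^{\beta(J+2\eta)}\Vert f\Vert_{\kappa-\epsilon}&&(\sigma\in\bR),\label{eq:d1}\\
|\langle\chi(\bar s),f\rangle|&\le e^{\beta(J+2\eta)}\Vert f\Vert_{\kappa-\epsilon}&&(|\sigma|\ge\sigma_0).\label{eq:d2}
\end{align}

\emph{Times away from the peak.} For $|\sigma|\ge\sigma_0$ we may apply (\ref{eq:pair}) to $u$. By (\ref{eq:ends}), $\langle\chi(\bar s),u(s)\rangle$ tends to $\langle v_+,S\varphi\rangle$ at $-\infty$ and to $0$ at $+\infty$. By (\ref{eq:d2}) and Lemma \ref{lem:dress}, its variation on $|\sigma|\ge\sigma_0$ is $\simeq0$.

Let $\theta(x)=\theta_0(x/\beta)$, where $\theta_0\in C_0^\infty(\bR^3;[0,1])$ equals one on the unit ball. Put $f:=(i\partial_s-h)(\theta u)$. The terms containing $1-\theta$ or $[H_0,\theta]$ are supported in $|x|\ge\beta$. So Lemma \ref{lem:dress} gives, for $|\sigma|\le\sigma_0$,
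\[\Vert(1-\theta)u\Vert_{\kappa-\epsilon}+\Vert f\Vert_{\kappa-\epsilon}\le Ce^{-\beta(\kappa^2\tau_*/2+4\eta)} .\]
By (\ref{eq:d2}) we may replace $u$ by $\theta u$ at $\sigma=\pm\sigma_0$. Then (\ref{eq:pair}) and (\ref{eq:d1}) yield
\[\langle v_+,S\varphi\rangle\simeq i\int_{-\sigma_0}^{\sigma_0}\langle\chi(\bar s),f\rangle\,d\sigma\simeq i\int_{-\sigma_0}^{\sigma_0}\langle\chi(\sigma),M_\sigma f\rangle\,d\sigma .\]

\emph{Times near the peak.} Put $\zeta(\sigma):=M_\sigma\theta u(s)$. Then
\[(i\partial_\sigma-h^e(\sigma))\zeta=M_\sigma(i\partial_s-h^e(s))\theta u=M_\sigma f+\beta M_\sigma V^iu .\]
By (\ref{eq:pair}) on the real axis,
\[\langle\chi(\sigma),M_\sigma f\rangle=i\partial_\sigma\langle\chi(\sigma),\zeta\rangle+\beta\langle\chi(\sigma),V^i\zeta\rangle-\beta\langle\chi(\sigma),M_\sigma V^iu\rangle .\]
We have $\Vert\chi(\sigma)\Vert=1$ and $\Vert\theta u\Vert_{\kappa-\epsilon}\le Ce^{-\beta\kappa^2\tau_*/2}$. So the integral of the first term is $\simeq0$ by (\ref{eq:ext2}), and that of the second by (\ref{eq:ext1}) with $\tau=0$. The third term gives
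\[\langle v_+,S\varphi\rangle\simeq\langle v(0),g\rangle=\langle v_+,g_+\rangle .\]
Take the supremum over $v_+$. \ep

\section{Asymptotics of the emitted wave}\label{sec:main}

We evaluate (\ref{eq:g}) by Laplace's method in $L^2$. First we show that the Coulomb tail may be integrated along the mean path. Take $\tau=0$ and $T=\beta\tau_*$ in (\ref{eq:FK}), and let
\[\Theta(x,\sigma):=Z\int_0^T\frac{dt}{m(x+X_te_1)},\qquad d(\xi):=\lim_{L\to\infty}\Big(\int_0^L\frac{dz}{\max(1,|\xi+ze_1|)}-\log L\Big).\]
The function $d$ is continuous on the closed unit ball, and $d(re_1)=1-r$ for $0\le r\le1$.

\begin{lemma}\label{lem:coulomb}
Uniformly for $|x|\le R$ and $|\sigma|\le\sigma_0$,
\begin{gather}
\bE\,\big|e^{-\int_0^TV^e(Y_t)dt-\Theta(x,\sigma)}-1\big|^2\le C/R,\label{eq:c1}\\
\Theta(x,\sigma)=\nu\log(\beta\Lambda/R)+\nu d(x/R)+O(\sigma^2\log\beta)+o(1).\label{eq:c2}
\end{gather}
\end{lemma}

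\noindent{\bf Proof.} Since $k_\sigma\ge k/2$, we have $X_t\ge\bar kt/2$. Hence $m_t:=m(x+X_te_1)\ge c(R+t)$. If $|B_t|\le m_t/2$, then $|1/m(Y_t)-1/m_t|\le2|B_t|/m_t^2$. Otherwise this difference is at most $1/R$, and $t\le4B^*/c$ with $B^*:=\sup_t(|B_t|-ct/4)$. So the exponent in (\ref{eq:c1}) is bounded in modulus by
\[C\int_0^\infty\frac{|B_t|\,dt}{(R+t)^2}+\frac{CB^*}R .\]
The variable $B^*$ has an exponential tail. By scaling, the integral has the law of $R^{-1/2}\int_0^\infty|B_t|(1+t)^{-2}dt$, and the last integral has all exponential moments by Jensen's inequality. Now (\ref{eq:c1}) follows from $|e^z-1|\le|z|e^{|z|}$.

By (\ref{eq:k}) and $X_t\le2m_t$ we have $\Theta(x,\sigma)=(1+O(\sigma^2))\Theta(x,0)$. So it suffices to prove (\ref{eq:c2}) for $\sigma=0$, where $X_t=\beta y(i\tau_*-it/\beta)$. For $t\le\sqrt\beta$ we may replace $X_t$ by $\kappa t$, and for $t\ge\sqrt\beta$ we may replace $m_t$ by $X_t$. The relative errors are $O(R\beta^{-1/2})$ and the integrals are $O(\log\beta)$. By the definitions of $d$ and $\Lambda$, the two ranges contribute
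\[\nu\log(\kappa\sqrt\beta/R)+\nu d(x/R)+o(1)\quad\text{and}\quad\nu\log(\Lambda\sqrt\beta/\kappa)+o(1).\]
Their sum is (\ref{eq:c2}). \ep

In real time the wave stays at distance of order $\beta$ from the nucleus. Define the unitary operators
\[(\cD_yf)(x):=\beta^{-3/4}f\big((x-\beta ye_1)/\sqrt\beta\big),\qquad\widehat{\cD_yf}(p)=\beta^{3/4}e^{-i\beta yp_1}\hat f(\sqrt\beta p),\]
where the Fourier transform is normalized to be unitary. For real $\sigma$,
\begin{equation}\label{eq:free}
U^0(\sigma,0)\cD_{y_0}=e^{-\frac{i\beta}2\int_0^\sigma A^2}\,\cD_{y(\sigma)}\,e^{-i\sigma D^2/2}.
\end{equation}

\begin{lemma}\label{lem:real}
Let $f$ be a Schwartz function and $t\in\bR$. Uniformly for $|\sigma|\le\beta^{1/20}$ and $y\ge y_0$, in norm,
\begin{align}
U(\sigma,0)\cD_{y_0}f&=e^{iZ\int_0^\sigma d\sigma'/y(\sigma')}\,U^0(\sigma,0)\cD_{y_0}f+o(1),\label{eq:r1}\\
e^{-it\beta H_0}\cD_ye^{-i\sigma D^2/2}f&=e^{itZ/y}\,\cD_ye^{-i(\sigma+t)D^2/2}f+o(1).\label{eq:r2}
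\end{align}
\end{lemma}

\noindent{\bf Proof.} Write $x=\beta ye_1+\sqrt\beta\xi$. For $|\xi|\le y_0\sqrt\beta/2$ we have $|\beta V+Z/y|\le C|\xi|/\sqrt\beta$. On the complement use $V\in L^2+L^\infty$ and the decay of $f$. This gives
\[\Vert(\beta V+Z/y)\cD_yf\Vert\le C\beta^{-1/2}\Vert\langle\xi\rangle^5f\Vert_\infty .\]
Moreover $\Vert\langle\xi\rangle^5e^{-i\sigma D^2/2}f\Vert_\infty\le C_f\langle\sigma\rangle^5$. By Duhamel's formula and (\ref{eq:free}), both errors are $O(\beta^{-1/2}\langle\sigma\rangle^6)$. \ep

\begin{propo}\label{prop:g}
Let $\hat f_*(P):=\exp(-\frac12\tau_1P_1^2-\frac12\tau_*(P_2^2+P_3^2))$. Then, in norm,
\[g=i\,c_\varphi\Lambda^\nu(\kappa E_*)^{-1/2}\,\beta^{\nu-1/4}e^{-\beta W}\big(\cD_{y_0}f_*+o(1)\big).\]
\end{propo}

\noindent{\bf Proof.} \emph{The source.} We claim that
\begin{equation}\label{eq:source}
R^{-\nu}\int e^{\nu d(x/R)}e^{\kappa x_1}V^i\varphi\,dx\to-2\pi c_\varphi,\qquad R^{-\nu}\int(1+e^{\kappa x_1})|V^i|\varphi\,dx\le C .
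\end{equation}
If $Z=0$, this follows from $\varphi=-\frac{e^{-\kappa|x|}}{2\pi|x|}*(V\varphi)$ by letting $x\to\infty$ along $e_1$.

If $Z>0$, bounded regions contribute $O(R^{-\nu})$. On the sphere $|x|=Rr$ the function $e^{\kappa x_1}$ concentrates in the direction $e_1$, with angular integral asymptotic to $2\pi e^{\kappa|x|}/(\kappa|x|)$. There $V^i=-Z(1-r)/|x|$. Dominated convergence gives the bound in (\ref{eq:source}) and the limit
\[-2\pi c_\varphi\int_0^1\nu r^{\nu-1}(1-r)e^{\nu(1-r)}dr=-2\pi c_\varphi\big[r^\nu e^{\nu(1-r)}\big]_0^1=-2\pi c_\varphi .\]

Define $F_\sigma:=e^{\Theta(\cdot,\sigma)}e^{-iA(s)x_1}e^{i\alpha(s)}V^i(\varphi+w(s))$. The term with $w$ is of relative size $O(e^{CR}/\beta)=o(1)$ in $L^1$. Since $0\le k_\sigma(\tau_*)\le\kappa$, (\ref{eq:c2}) and (\ref{eq:source}) give
\begin{equation}\label{eq:F1}
\Vert F_\sigma\Vert_{L^1}\le C\beta^{\nu+C\sigma^2}\qquad(|\sigma|\le\sigma_0).
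\end{equation}
For $\sigma=z/\sqrt\beta$ with $z$ fixed, $A(s)=i\kappa+O(\beta^{-1/2})$. So for each $P$
\begin{equation}\label{eq:F2}
\hat F_\sigma(P/\sqrt\beta)=-(2\pi)^{-1/2}(\beta\Lambda)^\nu(c_\varphi+o(1)).
\end{equation}

\emph{Removal of the tail.} We have $\bE|f'(Y_T)|^2\le T^{-3/2}\Vert f'\Vert^2$. The Cauchy--Schwarz inequality in (\ref{eq:FK}), together with (\ref{eq:c1}), shows that
\[\Vert e^{-i\beta\kappa^2s/2}g_\sigma-U^0(\sigma,s)F_\sigma\Vert\le CR^{-1/2}\beta^{-3/4}e^{\frac\beta2\int_0^{\tau_*}k_\sigma^2}\Vert F_\sigma\Vert_{L^1}.\]
The same bound without $R^{-1/2}$ holds for $\Vert U^0(\sigma,s)F_\sigma\Vert$. By (\ref{eq:k}) and (\ref{eq:F1}),
\begin{equation}\label{eq:dom}
\Vert g_\sigma\Vert\le C\beta^{\nu-3/4}e^{-\beta W}e^{-c\beta\sigma^2}\qquad(|\sigma|\le\sigma_0).
\end{equation}

\emph{The saddle point.} Write $e^{i\beta\kappa^2s/2}U^0(\sigma,s)=U^0(\sigma,0)e^{i\beta\Phi(D,s)}$, where
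\[\Phi(p,s):=\frac12\int_0^s\big((p+A(s')e_1)^2+\kappa^2\big)ds' .\]
For $p=P/\sqrt\beta$ and $\sigma=z/\sqrt\beta$, Taylor expansion at $(0,i\tau_*)$ gives
\[i\beta\Phi=-\beta W-i\beta y_0p_1-\tfrac12\tau_*P^2-\kappa P_1z-\tfrac12\kappa E_*z^2+o(1).\]
For fixed $z$ we also have $|e^{i\beta\Phi}|\le Ce^{-\beta W-\tau_*P^2/4}$, because $\Re A=O(\sigma)$ on the vertical segment. Let
\[\hat f_z(P):=\exp(-\tfrac12\tau_*P^2-\kappa P_1z-\tfrac12\kappa E_*z^2).\]
By (\ref{eq:F1}), (\ref{eq:F2}) and dominated convergence in $P$,
\[g_\sigma=-(2\pi)^{-1/2}c_\varphi(\beta\Lambda)^\nu\beta^{-3/4}e^{-\beta W}\big(U^0(\sigma,0)\cD_{y_0}f_z+o(1)\big).\]
By (\ref{eq:r1}), $U(0,\sigma)U^0(\sigma,0)\cD_{y_0}f_z=\cD_{y_0}f_z+o(1)$. In view of (\ref{eq:dom}) we may pass to the limit under the integral (\ref{eq:g}) in the variable $z$. The claim follows from $\int\hat f_z\,dz=(2\pi/\kappa E_*)^{1/2}\hat f_*$. \ep

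\noindent{\bf Proof of Theorem \ref{thm:main}.} Let $f_+$ be the outgoing asymptote of $U(\sigma,0)\cD_{y_0}f_*$. By Theorem \ref{thm:sfa} and Proposition \ref{prop:g} it suffices to show that
\begin{equation}\label{eq:goal}
\Vert\one(\beta H_0\ge\lambda)f_+\Vert^2\to I(\lambda),\qquad\Vert\one(H_0>-\delta)f_+\Vert^2\to I(-\infty).
\end{equation}
Put $\sigma_1=\beta^{1/20}$ and $f_1:=\cD_{y(\sigma_1)}e^{-i\sigma_1D^2/2}f_*$. By (\ref{eq:free}) and (\ref{eq:r1}), $U(\sigma_1,0)\cD_{y_0}f_*$ equals $f_1$ up to a phase and an error $o(1)$.

The vectors $e^{-itH_0}f_1$ are bounded in $H^1$, uniformly in $t$ and $\beta$. So Duhamel's formula gives, for $\sigma\ge\sigma_1$,
\[\Vert U(\sigma,\sigma_1)f_1-e^{-i\beta(\sigma-\sigma_1)H_0}f_1\Vert\le C\beta\int_{\sigma_1}^\infty|A|\to0 .\]
Thus the spectral measures of $\beta H_0$ in $f_+$ and in $f_1$ differ by $o(1)$ in total variation. By (\ref{eq:r2}) and $y(\sigma_1)\to y_\infty$,
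\[\langle f_1,e^{-it\beta H_0}f_1\rangle\to\int e^{-it(P^2/2-Z/y_\infty)}|\hat f_*(P)|^2dP\qquad(t\in\bR).\]
By L\'evy's continuity theorem the spectral measures converge weakly, with their total mass, to the image of $|\hat f_*|^2dP$ under $P\mapsto P^2/2-Z/y_\infty$. This image has no atoms, and (\ref{eq:goal}) follows. \ep

\section{Long pulses and the classical formulas}\label{sec:long}

Consider $q(s)=-{\mathcal F}e^{-s^2/L^2}\cos s$. It satisfies $({\bf A}).2$ with $a$ a sum of two Gaussians. For large $L$ the pulse has frequency $\omega$, peak field close to $F=\omega{\mathcal F}$, and Keldysh parameter $\gamma:=\kappa\omega/F=\kappa/{\mathcal F}$.

\begin{theorem}\label{thm:long}
Assume $({\bf A}).1$. For these pulses and every $\gamma>0$,
\[\lim_{L\to\infty}\lim_{\omega\to0}\omega\log\cP=-\kappa^2f(\gamma),\qquad f(\gamma):=\Big(1+\frac1{2\gamma^2}\Big)\operatorname{arsinh}\gamma-\frac{\sqrt{1+\gamma^2}}{2\gamma}.\]
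As $L\to\infty$, the other constants of Theorem \ref{thm:main} tend to
\[\tau_*=\operatorname{arsinh}\gamma,\quad\tau_1=\operatorname{arsinh}\gamma-\frac\gamma{\sqrt{1+\gamma^2}},\quad E_*=y_\infty={\mathcal F}\sqrt{1+\gamma^2},\quad\Lambda=2\kappa\gamma .\]
\end{theorem}

\noindent{\bf Proof.} The inner limit is $-2W$ by Theorem \ref{thm:main}. As $L\to\infty$, $q\to-{\mathcal F}\cos s$ locally uniformly in the complex plane. So the constants converge to those computed from $k(\tau)={\mathcal F}\sinh\tau$ and $y(i\tau)={\mathcal F}(\cosh\tau_*-\cosh\tau)$. For $\Lambda$ use that $\log\frac{\sinh((\tau_*+\tau)/2)}{\sinh((\tau_*-\tau)/2)}$ is a primitive of $\kappa/y(i\tau)$. The rest is elementary. \ep

The function $f$ is Keldysh's, and $\Lambda/\omega=2\kappa^2/F$ is the Coulomb factor of \cite{pp}. For hydrogen, with these limiting constants, the total yield in Theorem \ref{thm:main} is
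\[\frac{4\sqrt\pi\,\gamma^3}{\sqrt{1+\gamma^2}\;\tau_*\sqrt{\tau_1}}\;\omega^{-3/2}e^{-f(\gamma)/\omega}.\]
For small $\gamma$ we have $f(\gamma)\sim2\gamma/3$, and the prefactor is asymptotic to $4\sqrt{3\pi\gamma}\,\omega^{-3/2}$. This matches the static width $4F^{-1}e^{-2/(3F)}$ of \cite{hs}, integrated over one crest of the field. For large $\gamma$ we have $f(\gamma)=\log2\gamma-\frac12+o(1)$. This is the multiphoton power law $F^{2n}$ with $n=1/(2\omega)$.

\begin{remark}
In all our results the shape of the pulse is fixed before $\omega\to0$. They do not determine the sojourn time of \cite{abcf} in a strictly periodic field. That would require following the state for exponentially many cycles, during which resonances with excited levels can build up.
\end{remark}

\end{document}
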